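# The simple type conjecture for four-manifolds with positive first Betti number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Witten's simple type conjecture, over the integers, for every closed oriented smooth 4-manifold with $b^+\ge2$ and $b_1>0$. We also show that the Seiberg–Witten function annihilates the ideal generated by Alexander torsion in $H_1$. When $b^+=1$ and $b_1>0$, the numerical invariants of positive-dimensional moduli spaces are determined by the cohomology ring. The proof compares a manifold with its cyclic covers of large prime degree. The case $b_1=0$ of the conjecture remains open.

## 1. Introduction

Throughout, $X$ is a closed, connected, oriented smooth 4-manifold with $b^+(X)\ge1$ and a homology orientation. Put
$$\mathbb A(X)=\mathbb Z[U]\otimes\Lambda^*\big(H_1(X;\mathbb Z)/\text{torsion}\big),\qquad \deg U=2 .$$
The Seiberg–Witten invariant of a spin$^c$ structure $\mathfrak s$ is a homomorphism $SW_{X,\mathfrak s}:\mathbb A(X)\to\mathbb Z$, which we extend $\mathbb Q$-linearly. It vanishes outside the degree
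$$d(\mathfrak s)=\tfrac14\big(c_1(\mathfrak s)^2-2\chi(X)-3\sigma(X)\big).$$
The numerical invariant $SW_X(\mathfrak s)$ is $SW_{X,\mathfrak s}(U^{d(\mathfrak s)/2})$ if $d(\mathfrak s)$ is even and non-negative, and is $0$ otherwise.

**Simple type conjecture** (going back to Witten [Wi]; see [KNY, Conjecture 1.1]). *If $b^+(X)\ge2$ and $SW_X(\mathfrak s)\ne0$, then $d(\mathfrak s)=0$.*

### 1.1. Previous results

* The conjecture holds for Kähler surfaces (Witten [Wi]) and symplectic manifolds (Taubes [Ta]). It also holds when $X$ contains a non-torsion surface of genus $g\ge1$ and square $2g-2$ (see [OS1]).
* Stable homotopy theory gives divisibility constraints (Bauer–Furuta [BF]). Baraglia and Konno [BK] extended these to families and computed the Steenrod squares of the invariants.
* Kato, Nakamura and Yasui [KNY] proved the conjecture modulo 2 under a condition on the cohomology ring. Baraglia [Ba1] proved it modulo 2 for spin structures. For $b_1=0$, Kato, Kishimoto, Nakamura and Yasui [KKNY] bounded $d(\mathfrak s)$ for mod $p^r$ basic classes, under conditions on $r$ and $b^+$.
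* Frøyshov [Fr, Theorem 7] expresses $SW_X(\mathfrak s)$ as a Lefschetz number when $X$ contains a non-separating rational homology sphere. Since $U$ is nilpotent on reduced Floer homology, this implies the conjecture for such $X$. In the same way, Zemke's trace formulas [Ze] give an analogue of Theorem A below for the Heegaard Floer mixed invariants over $\mathbb F_2$.

### 1.2. New results

**Theorem A.** *Let $b^+(X)\ge2$. If $k\ge1$ and $0\le j<b_1(X)$, then*
$$SW_{X,\mathfrak s}(U^k\gamma_1\cdots\gamma_j)=0$$
*for every $\mathfrak s$ and all $\gamma_1,\dots,\gamma_j\in H_1(X;\mathbb Z)$. In particular, the simple type conjecture holds whenever $b_1(X)>0$.*

In the language of [BK], the invariants are cohomology classes $SW_k$ on the Jacobian torus of $X$. Theorem A says that for $k\ge1$ they vanish in every positive degree.

The omitted case $j=b_1(X)$ is the conjecture for $b_1=0$. Indeed, surgery on loops identifies these invariants with those of a manifold with $b_1=0$ [OS1, Proposition 2.2]. We do not settle that case in general. The next theorem does settle it for many fundamental groups, and it also covers $k=0$.

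A primitive class $a\in H^1(X;\mathbb Z)$ defines a connected infinite cyclic cover $X_\infty\to X$. The group $H_1(X_\infty;\mathbb Q)$ is a module over $\mathbb Q[t^{\pm1}]$. Let $\mathcal T(X)\subset H_1(X;\mathbb Q)$ be the span, over all primitive $a$, of the images of the torsion submodules. It depends only on $\pi_1(X)$.

**Theorem B.** *Let $b^+(X)\ge2$. Then $SW_{X,\mathfrak s}(\delta z)=0$ for all $\mathfrak s$, all $\delta\in\mathcal T(X)$ and all $z\in\mathbb A(X)$.*

When $b^+=1$, we follow [OS1] and label the two chambers by the components $\mathcal K$ of $\{w\in H^2(X;\mathbb R)\setminus 0: w^2\ge0\}$. A metric and a perturbation $\eta$ lie in the chamber $\mathcal K$ if
$$\int_X\eta\wedge\omega-2\pi c_1(\mathfrak s)\cdot[\omega]>0$$
for a self-dual harmonic form $\omega$ with $[\omega]\in\mathcal K$.

**Theorem C.** *Let $b^+(X)=1$, $b_1(X)>0$ and $d(\mathfrak s)>0$.*

1. *If $\langle c_1(\mathfrak s)\cup a\cup b,[X]\rangle=0$ for all $a,b\in H^1(X;\mathbb Z)$, then $SW_X(\mathfrak s)=0$ in both chambers.*
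2. *If $\langle c_1(\mathfrak s)\cup a\cup b,[X]\rangle<0$ for some $a,b$, then $SW_X(\mathfrak s)=0$ in the chamber containing $a\cup b$.*

*By the wall-crossing formula, $SW_X(\mathfrak s)$ is therefore determined in both chambers by $c_1(\mathfrak s)$ and the cohomology ring.*

Section 6 gives three consequences:

* All positive-degree invariants vanish for a wide class of fundamental groups.
* The adjunction inequality for surfaces of negative square holds without a simple type hypothesis when $b_1>0$.
* Torus surgery between simply connected manifolds preserves simple type.

### 1.3. The idea

Let $X_p$ be the $p$-fold cyclic cover defined by $a$. For every large prime $p$ we prove
$$SW_{X_p}(U^{pk})\equiv\pm SW_X(U^k)\pmod p .$$
All these covers contain a copy of one fixed essential surface of non-negative square, say of genus $g$. By an inequality of Ozsváth and Szabó, the left side is zero once $pk\ge g$. So for $k\ge1$ the integer $SW_X(U^k)$ is divisible by every large prime, and hence is zero.

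Congruences for free actions go back to Ruan–Wang, Szymik and Nakamura; see [Na] and the references there, and also [Ba2]. We prove the versions we need in full. Pulled-back perturbations are not generic, so, as in [BF] and [BK], we compute the invariants from a finite-dimensional model that needs no transversality.

## 2. Counting zeros modulo $p$

Let $W$ be an oriented rank $n$ vector bundle over an oriented $n$-manifold $T$ without boundary. A section $\sigma$ with compact zero set has an Euler number $e(\sigma)\in\mathbb Z$. It is the signed count of zeros after a generic compactly supported perturbation.

Let $p$ be an odd prime and let $G=\mathbb Z/p$, with generator $\tau$. A real representation splits as $R=R^G\oplus R'$. The summand $R'$ has a canonical complex structure, namely the one for which $\tau$ is complex linear with eigenvalues in the upper half-plane. Equivariant linear maps are complex linear on these summands. In particular, an orientation of $R$ induces one of $R^G$. We orient fixed sets and invariant subbundles by this rule.

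**Lemma 2.1.** *Suppose $G$ acts on $W\to T$ preserving orientations, and $\sigma$ is an equivariant smooth section with compact zero set. Suppose that $T^G=F\sqcup F'$, where $F$ and $F'$ are unions of components, and that*

* *$T_xT\cong W_x$ as representations for $x\in F$;*
* *$\dim (T_xT)^G<\dim W_x^G$ for $x\in F'$.*

*Then $e(\sigma)\equiv e(\sigma|_F)\pmod p$, where $\sigma|_F$ is regarded as a section of $W^G$.*

*Proof.* We make three equivariant, compactly supported perturbations.

First, choose a compactly supported section of $W^G\to T^G$ whose sum with $\sigma|_{T^G}$ is transverse to zero. Extend it to $T$ with compact support, average over $G$, and add it to $\sigma$. Now $\sigma$ has no zeros on $F'$ and finitely many on $F$.

Second, let $x\in F$ be a zero. The derivative of $\sigma$ at $x$ splits as $D^G\oplus D'$, with $D^G$ invertible. Choose an equivariant isomorphism $J:(T_xT)'\to W_x'$, and a real number $\varepsilon$ such that $D'+\varepsilon J$ is invertible. In an equivariant chart and trivialisation centred at $x$, add the section
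$$\xi\mapsto\varepsilon\beta(\xi)J\xi' ,$$
where $\beta$ is an invariant cutoff function equal to $1$ near $0$. This does not change $\sigma|_{T^G}$. It makes $x$ a nondegenerate zero of $\sigma$. Because $D'+\varepsilon J$ is complex linear, the sign of $x$ equals its sign as a zero of $\sigma|_F$. Do this at every such $x$.

The fixed zeros are now isolated, so the other zeros form a compact subset of $T\setminus T^G$. Third, make the induced section over the manifold $(T\setminus T^G)/G$ transverse by a compactly supported perturbation. The non-fixed zeros then come in orbits of $p$ points of equal sign. ∎

## 3. Finite-dimensional models

We recall the standard setting; see [Mo]. Fix a metric, a reference spin$^c$ connection, and a smooth self-dual perturbation $\eta$ for which there are no reducible solutions. We do not assume that $\eta$ is generic. Write $d=d(\mathfrak s)$.

An irreducible configuration is a pair $(\alpha,\phi)$ of class $L^2_4$, where $\alpha$ is an imaginary 1-form and $\phi\not\equiv0$ is a positive spinor. The group of $L^2_5$ maps $u:X\to S^1$ acts freely by
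$$u\cdot(\alpha,\phi)=(\alpha-u^{-1}du,\;u\phi).$$
The quotient $\mathcal B$ is a connected Hilbert manifold. The Seiberg–Witten equations define a Fredholm section $\psi$ of a Hilbert bundle $\mathcal E\to\mathcal B$, with compact zero set $M$. At each configuration, the linearised equations with gauge fixing form an elliptic operator $\mathcal D$ of index $d$. The homology orientation orients the line bundle $\det\mathcal D\to\mathcal B$.

The map $\mu:\mathbb A(X)\to H^*(\mathcal B;\mathbb Z)$ used to define the invariant has the following description, up to universal signs that play no role here.

* For $x\in X$, the character $u\mapsto u(x)$ defines a line bundle $\mathcal L_x\to\mathcal B$, and $\mu(U)=c_1(\mathcal L_x)$.
* For a loop $\ell$, the class $\mu([\ell])$ is represented by the map $\mathrm{hol}_\ell=\exp\int_\ell\alpha:\mathcal B\to S^1$.
* If $\nu$ is a closed 3-form Poincaré dual to $[\ell]$, then $\mu([\ell])$ is also represented by $h_\nu=\exp\int_X\alpha\wedge\nu$. Indeed, $\int_X\alpha\wedge\nu-\int_\ell\alpha$ is gauge invariant, so the two maps are homotopic.

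Since $M$ is compact, we can choose a finite-dimensional oriented vector space $V$ and a smooth bundle map $\lambda:\mathcal B\times V\to\mathcal E$ such that
$$D_b\psi-\lambda_b:T_b\mathcal B\oplus V\to\mathcal E_b$$
is onto for all $b\in M$. Let $T$ be a small open neighbourhood of $M\times0$ in
$$\{(b,v):\psi(b)=\lambda_b(v)\}.$$
By the implicit function theorem, $T$ is a manifold of dimension $d+\dim V$. It is oriented by $\det\mathcal D\otimes\det V$. Let $\iota:T\to\mathcal B$ and $f:T\to V$ be the projections, so that $f^{-1}(0)=M$. We call $(T,V,f)$ a *model*.

If $\theta_V$ is the orientation class of $(V,V\setminus0)$, then $f^*\theta_V$ has compact support, and
$$SW_{X,\mathfrak s}(z)=\langle\iota^*\mu(z)\cup f^*\theta_V,[T]\rangle .\tag{3.1}$$
This is the localised Euler class description of the invariant [Br]. To verify it, note that enlarging $V$ to $V\oplus V_1$ does not change the right side, because the old model is cut out transversely from the new one by the projection to $V_1$. So the right side is independent of the model. By the usual transversality argument, we may take $V$ to be a space of smooth self-dual forms perturbing $\eta$. For a small regular value $v$ of $f$, compactness shows that $f^{-1}(v)$ is the whole perturbed moduli space. Then (3.1) is the usual definition.

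Now let $h:\mathcal B\to(S^1)^m$ be a submersion whose components represent $\mu(\gamma_1),\dots,\mu(\gamma_m)$. Choose $\lambda$ so that $D_b\psi-\lambda_b$ is already onto when restricted to $\ker(d_bh)\oplus V$. After shrinking $T$, the map $h\circ\iota$ is then a submersion. Put
$$T_1=(h\circ\iota)^{-1}(1,\dots,1).$$
Suppose $2n+m=d$, and let $Q\to T_1$ be a complex vector bundle isomorphic to $\iota^*\mathcal L_x^{\oplus n}$. Then (3.1) becomes
$$SW_{X,\mathfrak s}(U^n\gamma_1\cdots\gamma_m)=\pm\, e(\sigma),\qquad \sigma=(f,0)\in\Gamma(T_1,V\oplus Q).\tag{3.2}$$

## 4. Two congruences for cyclic covers

Fix a primitive class $a\in H^1(X;\mathbb Z)$. Let $p$ be an odd prime that does not divide the order of the torsion subgroup of $H^2(X;\mathbb Z)$. Let $\pi:X_p\to X$ be the connected $G$-cover defined by $a$ modulo $p$.

Pull back $\mathfrak s$, the metric, the reference connection and $\eta$, and mark the resulting objects on $X_p$ with tildes. Harmonic projection commutes with $\pi^*$, and $\pi^*$ is injective on forms, so there are no reducible solutions on $X_p$. If $b^+(X_p)=1$, we use the chamber of the pulled-back data.

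The group $G$ acts on $\tilde{\mathcal E}\to\tilde{\mathcal B}$, and $\tilde\psi$ is equivariant. Since $p$ is odd and $\tilde{\mathcal B}$ is connected, $G$ preserves the orientation of $\det\tilde{\mathcal D}$.

**Lemma 4.1.** *Pullback identifies $(\mathcal B,\mathcal E,\psi)$ with $(\tilde{\mathcal B}^G,\tilde{\mathcal E}^G,\tilde\psi)$. At each point of $\mathcal B$, the equivariant index of $\tilde{\mathcal D}$ is $d\cdot\mathbb R[G]$.*

*Proof.* Suppose the gauge class of $(\alpha,\phi)$ is fixed by $G$. Regard $\alpha$ as a connection on the trivial line bundle $X_p\times\mathbb C$, and $\phi$ as a spinor with values in this bundle. Let $\Gamma$ be the group of unitary automorphisms of the bundle that cover deck transformations and preserve $(\alpha,\phi)$. The map $\Gamma\to G$ is onto by assumption, and injective because $\phi\not\equiv0$.

Thus $L=(X_p\times\mathbb C)/\Gamma$ is a line bundle on $X$ with $\pi^*L$ trivial. The transfer gives $p\,c_1(L)=0$, so $L$ is trivial by the choice of $p$. Hence $X_p\times\mathbb C$ has a continuous $\Gamma$-invariant unit section. Approximating it by a smooth section, averaging over $\Gamma$ and normalising gives such a section of class $L^2_5$. In the gauge it defines, the configuration is a pullback.

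If a gauge transformation $u$ relates two pulled-back configurations, then so does $\tau^*u$. Irreducibility gives $\tau^*u=u$, so $u$ descends to $X$. Therefore $\mathcal B\to\tilde{\mathcal B}^G$ is a bijection. The gauge-fixing slice through a pulled-back configuration is $G$-invariant, and its fixed part is the corresponding slice for $X$. So the bijection is a diffeomorphism, and it identifies the bundles and sections as stated.

Finally, the isotypic summands of $\tilde{\mathcal D}\otimes\mathbb C$ are the twists of $\mathcal D\otimes\mathbb C$ by the flat line bundles associated with the characters of $G$. Each has index $d$, by the index theorem. ∎

**Equivariant models.** Given any $(V_0,\lambda_0)$ for $X_p$, put $V=\mathbb R[G]\otimes V_0$ and extend $\lambda_0$ equivariantly. Taking an invariant neighbourhood gives a model $(T,V,f)$ on which $G$ acts, with $f$ equivariant. We shrink $T$ so that every component of $T$ and of $T^G$ meets $f^{-1}(0)$. Then $G$ preserves the orientation of $T$, and Lemma 4.1 gives
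$$[T_xT]-[V]=d\,[\mathbb R[G]]\quad\text{in }RO(G),\text{ for all }x\in T^G.\tag{4.1}$$

Taking invariants preserves surjectivity, so $(T^G,V^G,f)$ is a model for $X$. Its orientation as a model agrees, up to one overall sign, with its orientation as a fixed set. Indeed, over $\mathcal B$ we have $\tilde{\mathcal D}=\mathcal D\oplus\mathcal D'$ with $\mathcal D'$ complex linear. So the orientation of $\det\tilde{\mathcal D}$ induces one of $\det\mathcal D$. As $\mathcal B$ is connected, this is the chosen orientation or its opposite. At a fixed zero $x$ of $f$, the exact sequence
$$0\to\ker\mathcal D'\to(T_xT)'\to V'\to\operatorname{coker}\mathcal D'\to0$$
is complex linear, which proves the claim.

For $\hat\gamma\in H_1(X_p;\mathbb Z)$ define
$$N(\hat\gamma)=\hat\gamma\cdot\tau_*\hat\gamma\cdots\tau_*^{p-1}\hat\gamma\in\mathbb A(X_p).$$

**Proposition 4.2.** *Let $k,j\ge0$, let $\hat\gamma_1,\dots,\hat\gamma_j\in H_1(X_p;\mathbb Z)$, and let $\gamma_i=\pi_*\hat\gamma_i$. Put*
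$$z=U^k\gamma_1\cdots\gamma_j,\qquad \tilde z=U^{pk}N(\hat\gamma_1)\cdots N(\hat\gamma_j).$$

*(i) We have*
$$SW_{X_p,\tilde{\mathfrak s}}(\tilde z)\equiv\pm SW_{X,\mathfrak s}(z)\pmod p.$$

*(ii) Let $\ell\subset X$ be an embedded loop with $a([\ell])=1$, and let $\tilde\ell=\pi^{-1}(\ell)$, which is a single loop. Let $\hat\delta\in H_1(X_p;\mathbb Z)$ be $G$-invariant modulo torsion, and let $\delta=\pi_*\hat\delta$. Then*
$$SW_{X_p,\tilde{\mathfrak s}}\big(U^{p-1}[\tilde\ell]\,\hat\delta\,\tilde z\big)\equiv\pm SW_{X,\mathfrak s}\big([\ell]\,\delta\, z\big)\pmod p .$$

*Proof.* Since $d(\tilde{\mathfrak s})=pd$, both sides vanish unless $d=2k+j$ in (i), or $d=2k+j+2$ in (ii). We assume these equalities.

Represent the $\hat\gamma_i$ by loops $\ell_i$ whose projections to $X$ are embedded and disjoint. In (ii), take these projections disjoint from $\ell$ as well. Choose a point $x_0\in X$, lying on $\ell$ in (ii). Set
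$$\mathcal V=\bigoplus_{y\in\pi^{-1}(x_0)}\tilde{\mathcal L}_y .$$
This is a $G$-bundle over $\tilde{\mathcal B}$. Over $\mathcal B$ it is $\mathcal L_{x_0}\otimes\mathbb C[G]$.

**(i)** Let $h:\tilde{\mathcal B}\to(S^1)^{pj}$ record the holonomies around the $pj$ loops $\tau^r\ell_i$. It is equivariant for the permutation action, and it is a submersion because the loops are disjoint. Choose an equivariant model for which $h\circ\iota$ is a submersion. On $T_1$ put
$$Q=\iota^*\mathcal V^{\oplus k},\qquad W=V\oplus Q,\qquad \sigma=(f,0).$$
By (3.2), $e(\sigma)=\pm SW_{X_p,\tilde{\mathfrak s}}(\tilde z)$.

At each $x\in T_1^G$, equation (4.1) gives
$$[T_xT_1]-[W_x]=(d-j-2k)[\mathbb R[G]]=0 .$$
So Lemma 2.1 applies with $F=T_1^G$.

The set $F$ is cut out of $T^G$ by the conditions $\mathrm{hol}_{\pi\ell_i}=1$, and $W^G=V^G\oplus\iota^*\mathcal L_{x_0}^{\oplus k}$. These are the data of (3.2) for $X$ and $z$. The orientations agree up to an overall sign, because the extra signs depend only on the constant representation types of $Q$ and of the normal bundle of $T_1$. Hence $e(\sigma|_F)=\pm SW_{X,\mathfrak s}(z)$, proving (i).

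**(ii)** If $\hat\delta$ is torsion, both sides vanish. Otherwise let $\nu\ne0$ be the harmonic 3-form Poincaré dual to $\hat\delta$. It is $G$-invariant, so $\nu=\pi^*\nu_0$ for some $\nu_0$, and the map $h_\nu$ is $G$-invariant. The restriction of $h_\nu$ to $\mathcal B$ is $h_{p\nu_0}$. This represents $\mu(\delta)$, because for every closed 1-form $\beta$ on $X$,
$$\int_X\beta\wedge p\nu_0=\int_{X_p}\pi^*\beta\wedge\nu=\langle[\beta],\delta\rangle .$$

Now use
$$h=\big(\mathrm{hol}_{\tilde\ell},\ h_\nu,\ (\mathrm{hol}_{\tau^r\ell_i})_{r,i}\big):\tilde{\mathcal B}\to S^1\times S^1\times(S^1)^{pj},$$
with $G$ acting trivially on the first two factors. Integration over disjoint loops and integration against a non-zero smooth 3-form are linearly independent functionals on 1-forms. So $h$ is a submersion. Choose an equivariant model as before.

Over $h^{-1}(1,\dots,1)$, the connection $\alpha$ on $\tilde\ell\times\mathbb C$ has trivial holonomy. The values of its parallel sections at the points of $\pi^{-1}(x_0)$ form a $G$-invariant line subbundle $\mathcal P\subset\mathcal V$. This line bundle projects isomorphically onto each summand $\tilde{\mathcal L}_y$. So, forgetting the action, $\mathcal V/\mathcal P\cong\tilde{\mathcal L}_y^{\oplus(p-1)}$. On $T_1$ put
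$$Q=\iota^*\big(\mathcal V/\mathcal P\oplus\mathcal V^{\oplus k}\big),\qquad W=V\oplus Q,\qquad\sigma=(f,0).$$
By (3.2), $e(\sigma)$ is the left side of (ii), up to sign.

On $\mathcal B$ we have $\mathrm{hol}_{\tilde\ell}=(\mathrm{hol}_\ell)^p$. Hence $T_1^G=F\sqcup F'$, where $\mathrm{hol}_\ell=1$ on $F$ and $\mathrm{hol}_\ell$ is a non-trivial $p$-th root of unity on $F'$. At a fixed point $x$, the values of a parallel section at successive points of $\pi^{-1}(x_0)$ differ by the factor $\mathrm{hol}_\ell^{-1}$. Thus $G$ acts on the fibre of $\mathcal P$ by a complex character $\rho$, which is trivial exactly when $x\in F$. Regarding $\rho$ as a real 2-dimensional representation, (4.1) gives
$$\begin{aligned}[T_xT_1]-[W_x]&=(d-j)[\mathbb R[G]]-2[\mathbb R]-\big((2k+2)[\mathbb R[G]]-[\rho]\big)\\&=[\rho]-2[\mathbb R].\end{aligned}$$
This is zero on $F$, and its invariant part has dimension $-2$ on $F'$. So Lemma 2.1 applies.

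On $F$ we have $(\mathcal V/\mathcal P)^G=0$, so $W^G=V^G\oplus\iota^*\mathcal L_{x_0}^{\oplus k}$. The set $F$ is cut out of $T^G$ by
$$\mathrm{hol}_\ell=h_{p\nu_0}=\mathrm{hol}_{\pi\ell_1}=\dots=\mathrm{hol}_{\pi\ell_j}=1 .$$
Replacing $(\mathrm{hol}_\ell)^p$ by $\mathrm{hol}_\ell$ changes neither transversality nor the co-orientation. As in (i), formula (3.2) for $X$ now gives $e(\sigma|_F)=\pm SW_{X,\mathfrak s}([\ell]\delta z)$. ∎

## 5. Proofs of the theorems

We use the following case of the higher type adjunction inequality. It holds for any value of $b_1$.

**Theorem 5.1** (Ozsváth–Szabó [OS1, Theorem 1.4]). *Let $Z$ be a closed, connected, oriented smooth 4-manifold with spin$^c$ structure $\mathfrak t$. Let $\Sigma\subset Z$ be a connected embedded surface of genus $g\ge1$, with $[\Sigma]$ non-torsion and $\Sigma\cdot\Sigma\ge0$. Let $w\in\mathbb A(Z)$.*

* *If $b^+(Z)\ge2$ and $SW_{Z,\mathfrak t}(U^mw)\ne0$, then*
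$$|\langle c_1(\mathfrak t),[\Sigma]\rangle|+\Sigma\cdot\Sigma+2m\le2g-2.$$
* *If $b^+(Z)=1$, if $-\langle c_1(\mathfrak t),[\Sigma]\rangle+\Sigma\cdot\Sigma\ge0$, and if $SW_{Z,\mathfrak t}(U^mw)\ne0$ in the chamber containing $PD[\Sigma]$, then*
$$-\langle c_1(\mathfrak t),[\Sigma]\rangle+\Sigma\cdot\Sigma+2m\le2g-2.$$

In both cases $m<g$.

Let $a\in H^1(X;\mathbb Z)$ be primitive. Let $Y\subset X$ be a regular fibre of a smooth map $X\to S^1$ representing $a$.

**Lemma 5.2.** *There is a closed oriented embedded surface $\Sigma_0\subset X\setminus Y$, possibly disconnected, whose class in $H_2(X;\mathbb Z)$ is non-torsion and has non-negative square.*

*Proof.* Suppose first that $H_2(Y;\mathbb Q)\to H_2(X;\mathbb Q)$ is non-zero. Take a surface in $Y$ that is non-torsion in $X$, and push it off $Y$. It has square zero.

Otherwise, by duality, $H^2(X;\mathbb Q)\to H^2(Y;\mathbb Q)$ is zero. Then
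$$H_2(X\setminus Y;\mathbb Q)\cong H^2(X,Y;\mathbb Q)\longrightarrow H^2(X;\mathbb Q)\cong H_2(X;\mathbb Q)$$
is onto. Since $b^+(X)\ge1$, some integral class in $X\setminus Y$ has positive square. Represent it by an embedded surface. ∎

**Proposition 5.3.** *Let $\Sigma_0$ be any surface as in Lemma 5.2. If $b^+(X)=1$, orient it so that $\langle c_1(\mathfrak s),[\Sigma_0]\rangle\le0$, and use the chamber containing $PD[\Sigma_0]$. Then there is an integer $g$ such that, for all sufficiently large primes $p$,*
$$SW_{X_p,\tilde{\mathfrak s}}(U^gw)=0\qquad\text{for all }w\in\mathbb A(X_p).$$

*Proof.* The cover $X_\infty\to X$ is trivial over $X\setminus Y$, so $\Sigma_0$ lifts to $X_\infty$. Join the components of a lift by tubes and add a handle. This gives a connected surface $\Sigma\subset X_\infty$ of some genus $g\ge1$.

Since $\Sigma$ is compact, it embeds in $X_p=X_\infty/p\mathbb Z$ for all large $p$. In $X_p$ we have
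$$\pi_*[\Sigma]=[\Sigma_0],\qquad\Sigma\cdot\Sigma=\Sigma_0\cdot\Sigma_0,\qquad\langle c_1(\tilde{\mathfrak s}),[\Sigma]\rangle=\langle c_1(\mathfrak s),[\Sigma_0]\rangle .$$
In particular $[\Sigma]$ is non-torsion and has non-negative square.

We have $b^+(X_p)\ge b^+(X)$. If $b^+(X_p)\ge2$, apply the first part of Theorem 5.1.

If $b^+(X_p)=1$, let $\omega$ be a self-dual harmonic form on $X$ with $\int_{\Sigma_0}\omega>0$. Then $\pi^*\omega$ spans the self-dual harmonic forms on $X_p$, and $\int_\Sigma\pi^*\omega>0$. Pullback multiplies the quantity defining the chamber by $p$. So the pulled-back data lie in the chamber containing $PD[\Sigma]$, and the second part of Theorem 5.1 applies. ∎

**Proof of Theorem A.** Since $j<b_1(X)$, some primitive $a\in H^1(X;\mathbb Z)$ vanishes on $\gamma_1,\dots,\gamma_j$. Loops representing these classes lift to closed loops in every $X_p$. So Proposition 4.2(i) applies to $z=U^k\gamma_1\cdots\gamma_j$ for every large prime $p$.

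The class $\tilde z$ is divisible by $U^{pk}$, and $k\ge1$. By Proposition 5.3, $SW_{X_p,\tilde{\mathfrak s}}(\tilde z)=0$ for large $p$. Thus $SW_{X,\mathfrak s}(z)$ is divisible by every large prime, so it is zero. ∎

**Proof of Theorem B.** By linearity and clearing denominators, we may assume the following. For some primitive $a$, the class $\delta$ is the image of a class $\delta_\infty\in H_1(X_\infty;\mathbb Z)$ that is annihilated by a non-zero polynomial $\Delta\in\mathbb Z[t]$.

Let $\hat\delta$ be the image of $\delta_\infty$ in $H_1(X_p;\mathbb Z)$. It is annihilated by both $\Delta$ and $t^p-1$. Suppose $p-1>\deg\Delta$. Since the $p$-th cyclotomic polynomial is irreducible, the greatest common divisor of $\Delta$ and $t^p-1$ in $\mathbb Q[t]$ divides $t-1$. So $\hat\delta$ is $G$-invariant modulo torsion.

Choose an embedded loop $\ell$ with $a([\ell])=1$. The group $\mathbb A(X)$ is spanned by elements $z$ and $[\ell]z$, where $z=U^k\gamma_1\cdots\gamma_j$, $k\ge0$, and $a(\gamma_i)=0$ for all $i$. For all large primes $p$, Proposition 4.2 gives
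$$SW_{X,\mathfrak s}(\delta z)\equiv\pm SW_{X_p,\tilde{\mathfrak s}}\big(N(\hat\delta)\tilde z\big)\pmod p,$$
$$SW_{X,\mathfrak s}([\ell]\delta z)\equiv\pm SW_{X_p,\tilde{\mathfrak s}}\big(U^{p-1}[\tilde\ell]\hat\delta\tilde z\big)\pmod p .$$
The first right side is zero because $N(\hat\delta)=\hat\delta^{\,p}=0$ in the exterior algebra. The second is zero for large $p$ by Proposition 5.3. So both left sides are divisible by every large prime, and hence vanish. ∎

**Proof of Theorem C.** We may assume $d(\mathfrak s)=2k>0$. Since $d(\mathfrak s)\equiv 1-b_1+b^+\pmod 2$, the number $b_1(X)$ is then even. The proof of Theorem A, with $j=0$, shows that $SW_X(\mathfrak s)=0$ in any chamber of the kind specified in Proposition 5.3. By Lemma 5.2 there is at least one such chamber.

The wall-crossing formula ([LL]; see also [BK, §5.3]) says that the invariants in the two chambers differ, up to sign, by the Pfaffian of the form
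$$(a,b)\mapsto\tfrac12\langle c_1(\mathfrak s)\cup a\cup b,[X]\rangle\quad\text{on }H^1(X;\mathbb Z).$$
In case 1 this Pfaffian is zero, so both invariants vanish.

In case 2 we may take $a$ primitive, by moving a scalar factor to $b$. Intersect $Y$ transversely with a hypersurface dual to $b$, and push the intersection off $Y$. This gives a surface $\Sigma_0$ dual to $a\cup b$. It has square zero, and it is non-torsion because $\langle c_1(\mathfrak s),[\Sigma_0]\rangle<0$. For this surface, the chamber of Proposition 5.3 is the one containing $a\cup b$. ∎

## 6. Consequences

In this section $b^+(X)\ge2$.

**Lemma 6.1.** *For all $a\in H^1(X;\mathbb Q)$ and $h\in H_2(X;\mathbb Q)$, the cap product $a\cap h$ lies in $\mathcal T(X)$.*

*Proof.* We may assume that $a$ is primitive and that $h$ is represented by a surface $S$ transverse to $Y$. Then $S\cap Y$ represents $\pm a\cap h$. Cut $S$ along $Y$ and lift it to $X_\infty$. The resulting chain has boundary $\pm(t-1)c$, where $c$ is a lift of $S\cap Y$. So $[c]$ is annihilated by $t-1$. ∎

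Ozsváth and Szabó [OS2] use a stronger notion of simple type: the whole homomorphism $SW_{X,\mathfrak s}$ vanishes whenever $d(\mathfrak s)>0$. This fails for $K3\,\#\,(S^1\times S^3)$, so some hypothesis is needed. Recall that a group is *large* if it has a finite-index subgroup that maps onto a non-abelian free group.

**Corollary 6.2.** *Let $b_1(X)>0$.*

1. *If the cup product on $H^1(X;\mathbb Q)$ is not identically zero, then $SW_{X,\mathfrak s}(Uz)=0$ for all $\mathfrak s$ and all $z\in\mathbb A(X)$.*
2. *Suppose that every non-zero $b\in H^1(X;\mathbb Q)$ satisfies $a\cup b\ne0$ for some $a\in H^1(X;\mathbb Q)$. Alternatively, suppose that $b_1(X)\ge2$ and $\pi_1(X)$ is not large. Then $SW_{X,\mathfrak s}$ vanishes identically whenever $d(\mathfrak s)>0$.*

*Proof.* In part 1, Lemma 6.1 gives $\mathcal T(X)\ne0$. So a generator of the top exterior power of $H_1(X;\mathbb Q)$ is divisible by an element of $\mathcal T(X)$. Theorem B then covers the one case that Theorem A omits.

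For part 2, by Theorems A and B it suffices to show that $\mathcal T(X)=H_1(X;\mathbb Q)$. Under the first hypothesis, Lemma 6.1 shows that no non-zero $b$ vanishes on $\mathcal T(X)$, which proves this.

For the second hypothesis we use a theorem of Howie [Ho]: a finitely presented group is large if some infinite cyclic cover has $H_1(\,\cdot\,;\mathbb Q)$ of positive rank over $\mathbb Q[t^{\pm1}]$. So here every $H_1(X_\infty;\mathbb Q)$ is a torsion module, and $\mathcal T(X)\supset\ker a$ for every primitive $a$. When $b_1\ge2$, these kernels span $H_1(X;\mathbb Q)$. ∎

Part 2 applies, for example, whenever $\pi_1(X)$ is $\mathbb Z^n$ with $n\ge2$, or the group of a closed orientable surface of positive genus.

For surfaces of negative square, the next inequality was proved in [OS2, Corollary 1.7] assuming the stronger form of simple type.

**Corollary 6.3.** *Let $b_1(X)>0$ and $SW_X(\mathfrak s)\ne0$. Every closed, connected, oriented embedded surface $\Sigma\subset X$ of genus $g\ge1$ satisfies*
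$$|\langle c_1(\mathfrak s),[\Sigma]\rangle|+\Sigma\cdot\Sigma\le2g-2 .$$

*Proof.* By Theorem A, $d(\mathfrak s)=0$. The inequality is trivial if $[\Sigma]$ is torsion. For other classes of non-negative square it follows from Theorem 5.1.

Suppose that $\Sigma\cdot\Sigma=-n<0$ and that the inequality fails. By parity,
$$|\langle c_1(\mathfrak s),[\Sigma]\rangle|=2g+n+2m\quad\text{for some }m\ge0 .$$
Orient $\Sigma$ so that the pairing is positive, and put $\mathfrak s'=\mathfrak s+PD[\Sigma]$. Let $A_i,B_i$ be the images in $H_1(X)$ of a symplectic basis of $H_1(\Sigma)$. The relation of [OS2, Theorem 1.3] reads
$$SW_{X,\mathfrak s'}\Big(U^m\prod_{i=1}^g(U-A_iB_i)\Big)=SW_{X,\mathfrak s}(1)\ne0 .$$

With $\theta=\sum_iA_iB_i$, the product equals $\sum_{r=0}^g(-1)^rU^{g-r}\theta^r/r!$. The contraction of $\theta$ with any $a\in H^1(X;\mathbb Q)$ is $\pm a\cap[\Sigma]$, which lies in $\mathcal T(X)$ by Lemma 6.1. Hence $\theta\in\Lambda^2\mathcal T(X)$, and Theorem B removes all terms with $r>0$. What remains is $SW_{X,\mathfrak s'}(U^{m+g})\ne0$, which contradicts Theorem A. ∎

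Finally, Theorem A has a consequence for simply connected manifolds. A *torus surgery* removes an embedded $T^2\times D^2$ and reglues it.

**Corollary 6.4.** *Suppose $X$ and $X'$ are simply connected and related by a torus surgery. Then $X$ has simple type if and only if $X'$ does.*

*Proof.* Let $Z$ be the common complement of the two tori. In either manifold, the torus is homologically non-trivial exactly when $b_1(Z)=0$. In that case both manifolds have simple type, by Theorem 5.1 with $g=1$.

Otherwise both tori are null-homologous. Then $b^+(Z)=b^+(X)$, and $H_1(Z)\cong\mathbb Z$ is generated by either meridian, $m$ or $m'$. Let $c_1,c_2$ be a basis of the kernel of $H_1(\partial Z)\to H_1(Z)$. Then $m'=\pm m+qc_1+rc_2$ for some integers $q,r$.

Let $\mathfrak k$ be a spin$^c$ structure on $Z$ whose determinant is trivial on $\partial Z$. For a primitive $c\in H_1(\partial Z)$, let $Z(c)$ be the filling of $Z$ in which $c$ bounds a disc. Let $\Phi(c)$ be the sum of the numerical invariants of $Z(c)$ over all extensions of $\mathfrak k$. The formula of Morgan, Mrowka and Szabó [MMS] says that, with suitable homology orientations, $\Phi$ is the restriction of a linear function on $H_1(\partial Z)$.

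All extensions of $\mathfrak k$, over all fillings, have the same formal dimension, because the Euler characteristic, the signature and the square of the Chern class are the same. Suppose this dimension is positive. The fillings $Z(c_1)$ and $Z(c_2)$ have $b_1=1$ and $b^+\ge2$, so Theorem A gives $\Phi(c_1)=\Phi(c_2)=0$. Hence $\Phi(m')=\pm\Phi(m)$.

Since the tori are null-homologous, restriction identifies the spin$^c$ structures of each of $X$ and $X'$ with the set of such $\mathfrak k$. So $X$ and $X'$ have the same invariants, up to sign, in every positive dimension. ∎

This links the remaining simply connected case to a question of Stern [St]. Suppose any two homeomorphic simply connected 4-manifolds are related by torus surgeries through simply connected manifolds. For simply connected $X$, the blow-up $X\#\overline{\mathbb{CP}}{}^2$ is homeomorphic to a connected sum of copies of $\mathbb{CP}^2$ and $\overline{\mathbb{CP}}{}^2$, whose invariants vanish. Corollary 6.4 and the blow-up formula would then show that $X$ has simple type.

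## References

[Ba1] D. Baraglia, *The mod 2 Seiberg–Witten invariants of spin structures and families of spin structures*, preprint (2023).

[Ba2] D. Baraglia, *Equivariant Seiberg–Witten theory*, arXiv:2406.00642.

[BK] D. Baraglia, H. Konno, *On the Bauer–Furuta and Seiberg–Witten invariants of families of 4-manifolds*, J. Topol. 15 (2022).

[BF] S. Bauer, M. Furuta, *A stable cohomotopy refinement of Seiberg–Witten invariants: I*, Invent. Math. 155 (2004).

[Br] R. Brussee, *The canonical class and the $C^\infty$ properties of Kähler surfaces*, New York J. Math. 2 (1996).

[Fr] K. Frøyshov, *Monopole Floer homology for rational homology 3-spheres*, Duke Math. J. 155 (2010); arXiv:0809.4842.

[Ho] J. Howie, *Free subgroups in groups of small deficiency*, J. Group Theory 1 (1998).

[KKNY] T. Kato, D. Kishimoto, N. Nakamura, K. Yasui, *Upper bounds for virtual dimensions of Seiberg–Witten moduli spaces*, arXiv:2111.15201.

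[KNY] T. Kato, N. Nakamura, K. Yasui, *The simple type conjecture for mod 2 Seiberg–Witten invariants*, arXiv:2009.06791.

[LL] T.-J. Li, A. Liu, *General wall crossing formula*, Math. Res. Lett. 2 (1995).

[Mo] J. Morgan, *The Seiberg–Witten Equations and Applications to the Topology of Smooth Four-Manifolds*, Princeton University Press, 1996.

[MMS] J. Morgan, T. Mrowka, Z. Szabó, *Product formulas along $T^3$ for Seiberg–Witten invariants*, Math. Res. Lett. 4 (1997), 915–929.

[Na] N. Nakamura, *Mod $p$ equality theorem for Seiberg–Witten invariants under $\mathbb Z_p$-actions*, arXiv:0905.3022.

[OS1] P. Ozsváth, Z. Szabó, *Higher type adjunction inequalities in Seiberg–Witten theory*, J. Differential Geom. 55 (2000); arXiv:math/0005268.

[OS2] P. Ozsváth, Z. Szabó, *The symplectic Thom conjecture*, Ann. of Math. 151 (2000); arXiv:math/9811087.

[St] R. Stern, *Will we ever classify simply-connected smooth 4-manifolds?*, Clay Math. Proc. 5 (2006).

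[Ta] C. Taubes, *SW ⇒ Gr: from the Seiberg–Witten equations to pseudo-holomorphic curves*, J. Amer. Math. Soc. 9 (1996).

[Wi] E. Witten, *Monopoles and four-manifolds*, Math. Res. Lett. 1 (1994).

[Ze] I. Zemke, *Duality and mapping tori in Heegaard Floer homology*, arXiv:1801.09270.
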